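\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fc}{\mathfrak c}
\newcommand{\Nm}{\mathbf N}
\newcommand{\un}{\mathsf n}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Tr}{Tr}
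\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}

\title{Equidistribution of the roots of a quadratic congruence\\ modulo the primes of a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Duke, Friedlander and Iwaniec, and T\'oth, proved that the roots of an irreducible quadratic polynomial modulo the rational primes are equidistributed. We prove the corresponding statement over every number field, with a power saving in the error term. The roots are also independent of all Hecke characters of the quadratic extension defined by the polynomial.

The linear sums that arise are values of Poincar\'e series on an $S$-arithmetic quotient of $SL_2$. A second moment bounds them when the level is below the square root of the modulus. To pass this point we cut the sum into narrow sectors and use a fourth moment.
\end{abstract}

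\section{Introduction}
Fix an irreducible quadratic polynomial $f\in\Z[Y]$. Each solution of
\[
f(\nu)\equiv0\pmod p
\]
gives a point $\nu/p$ of the circle $\R/\Z$. The following theorem is due to Duke, Friedlander and Iwaniec~\cite{DFI} for negative discriminant, and to T\'oth~\cite{To} for positive discriminant.

\begin{theorem}
The points $\nu/p$, with $p\le X$ prime, become equidistributed in $\R/\Z$ as $X\to\infty$.
\end{theorem}

The same question can be asked over any number field. For example, a square root $\nu$ of $2$ modulo a Gaussian prime $\varpi$ gives a point $\nu/\varpi$ of $\mathbb C/\Z[i]$. In rational terms, one is asking about the points
\[
\Bigl(\frac{a\nu}p,\frac{b\nu}p\Bigr)\in\R^2/\Z^2,\qquad p=a^2+b^2,\quad \nu^2\equiv2\pmod p.
\]

Over $\Q$ there is a substantial literature. For unrestricted moduli, Hooley obtained a power saving in the quadratic case~\cite{Ho1} and equidistribution in every degree at least two~\cite{Ho2}. Kowalski and Soundararajan~\cite{KS} and Wang~\cite{Wa} have generalized the latter result. For prime moduli, Homma~\cite{Hom} saved a power of the logarithm in the discrepancy, and Grimmelt and Merikoski~\cite{GM2} obtained uniformity in the discriminant. Musicantov and Zehavi~\cite{MZ} showed that for $f=Y^2+1$ the root is independent of the angle of the Gaussian prime above $p$.

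To our knowledge, the problem for prime moduli has remained open over every number field other than $\Q$. We settle it for all number fields.

\subsection{The problem}
Let $F$ be a number field of degree $n$, with ring of integers $\cO$ and different $\mathfrak D$. Put $F_\infty=F\otimes\R$, fix a norm $\|\cdot\|$ on it, and give the torus $\T=F_\infty/\cO$ total volume $1$. A \emph{box} in $\T$ is a product of arcs with respect to a fixed $\Z$-basis of $\cO$. Let $f\in\cO[Y]$ be quadratic and irreducible over $F$, let $\theta$ be a root of $f$, and let $E=F(\theta)$.

To normalize a root we must divide it by a generator of the modulus, and this involves the class group and the units. We therefore fix a nonzero ideal $\fc\subseteq\cO$ and consider the set $\cR$ of pairs $(\varpi,\nu)$ such that
\[
\varpi\cO=\fc\fp\ \text{ for a prime }\fp\nmid\fc,\qquad \nu\in\fc/\varpi\cO,\qquad f(\nu)\equiv0\pmod\fp .
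\]
Since $\fc/\varpi\cO\cong\cO/\fp$, the element $\nu$ runs over all roots modulo $\fp$. The point $\nu/\varpi\in\T$ is well defined. Fix a compact convex set $\Omega\subset F_\infty^\times$ with nonempty interior, and put
\[
\cR(T)=\{(\varpi,\nu)\in\cR:\varpi\in T\Omega\},\qquad X=T^n .
\]

\begin{theorem}[Main Theorem]\label{main}
There is a constant $0<\kappa<1$, depending only on $n$, such that
\[
\#\{(\varpi,\nu)\in\cR(T):\nu/\varpi\in B\}=\vol(B)\,\#\cR(T)+O(X^{1-\kappa})
\]
as $T\to\infty$, uniformly over boxes $B\subseteq\T$. The implied constant depends on $F$, $f$, $\fc$ and $\Omega$.
\end{theorem}

\noindent\textbf{Remark}: by the prime number theorem of Hecke and Mitsui~\cite{Mi}, either $\#\cR(T)\asymp X/\log X$, or class field theory forces $\cR(T)$ to be empty for large $T$. The second case requires $E/F$ to be unramified at all finite places. It never occurs if $\fc=\cO$ and $\Omega$ is totally positive.

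\subsection{Weyl sums and consequences}
When $\fp$ is large, a pair $(\varpi,\nu)$ determines a prime $\fP$ of $E$ above $\fp$, through $\theta\equiv\nu\pmod\fP$. Write $e(x)=\exp(2\pi ix)$. The Main Theorem will follow from the next bound.

\begin{theorem}\label{weyl}
Fix a unitary Hecke character $\chi$ of $E$. Let $H\ge1$, and let $0\ne h\in\mathfrak D^{-1}$ satisfy $\|h\|\le H$. Let $w$ be a smooth function supported in a fixed compact subset of $F_\infty^\times$, whose derivatives of order $j\ge0$ are $O_j(H^j)$. Then, for large $T$,
\[
\sum_{(\varpi,\nu)\in\cR}\chi(\fP)\,w(\varpi/T)\,e\bigl(\Tr_{F/\Q}(h\nu/\varpi)\bigr)\ll_\varepsilon H^{C}X^{47/48+\varepsilon},
\]
where $C$ depends only on $n$.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(a)] Let $\chi_1,\dots,\chi_k$ be unitary Hecke characters of $E$, and put $\boldsymbol\chi=(\chi_1,\dots,\chi_k)$. For every continuous function $\Theta$ on $\Omega\times(S^1)^k\times\T$,
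\[
\sum_{\cR(T)}\Theta\bigl(\varpi/T,\boldsymbol\chi(\fP),\nu/\varpi\bigr)
=\sum_{\cR(T)}\int_\T\Theta\bigl(\varpi/T,\boldsymbol\chi(\fP),x\bigr)\,dx+o\Bigl(\frac X{\log X}\Bigr).
\]
\item[(b)] For infinitely many $\nu\in\cO$, the value $f(\nu)$ is divisible by a principal prime ideal of norm greater than $\|\nu\|^{n(1+\kappa/2)}$.
\end{enumerate}
\end{corollary}

Part (a) with $F=\Q$ and $f=Y^2+1$ gives the theorem of~\cite{MZ}. Part (b) is an analogue of Hooley's theorem~\cite{Ho3} on the greatest prime factor of a quadratic polynomial.

\medskip\noindent\textbf{Remark}: as in~\cite{DFI}, the result can be read as a statement about Sali\'e sums. Take $\fc=\cO$ and $f=Y^2-D$, and put $e_\varpi(x)=e(\Tr_{F/\Q}(hx/\varpi))$. For $(\varpi,\nu)\in\cR$ with $\fp$ large, Sali\'e's evaluation is
\[
\sum_{xy\equiv1\ (\varpi)}\Bigl(\frac x\varpi\Bigr)e_\varpi(x+Dy)
=\bigl(e_\varpi(2\nu)+e_\varpi(-2\nu)\bigr)\sum_{x\ (\varpi)}\Bigl(\frac x\varpi\Bigr)e_\varpi(x).
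\]
So over every number field the angles of these sums are uniformly distributed as $\varpi$ runs over the split primes.

\subsection{The connection with $SL_2$}
Let $N$ denote the norm from $E$ to $F$. For a matrix $g=\smat abcd$ put
\begin{equation}\label{defs}
\xi(g)=c\theta+d,\qquad \nu(g)=ac\,N\theta+ad\,(\theta+\bar\theta)+bd,\qquad x(g)=\frac{\nu(g)}{N\xi(g)} .
\end{equation}
With $\un(y)=\smat1y01$, direct computation gives
\begin{equation}\label{ident}
(a\bar\theta+b)(c\theta+d)=\nu(g)-\theta\det g,\qquad x\bigl(\un(y)\diag(t^{-1},t)g\bigr)=y+t^{-2}x(g).
\end{equation}
Thus an integral matrix of determinant one carries a modulus $N\xi(g)$, a root $\nu(g)$ and a normalized root $x(g)$. Summing over matrices turns a Weyl sum into a value of a Poincar\'e series. The generator $\varpi$ and the Hecke characters depend on all of $\xi(g)$, not only on its absolute value. We therefore work on the group rather than on the symmetric space, as is done over $\Q$ in~\cite{MZ} and~\cite{GM1}.

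\subsection{Outline of the method}
In Section~\ref{prelim} we pass to $S$-integers, which removes the class groups and treats all places alike. In Section~\ref{overview} we state the bound for a linear sum of length $M$ and level $Q$.

In Section~\ref{second} we bound a value of the Poincar\'e series by $L^2$ norms, and these by Kloosterman sums. This is the mechanism of~\cite{DFI}, extended to the non-spherical case in~\cite{MZ}. A local Sobolev inequality replaces their spectral expansion. The bound is nontrivial for $Q<M^{1-\varepsilon}$.

In Section~\ref{fourth} we reach $Q<M^{4/3-\varepsilon}$. We write the summand in terms of the action of $SL_2$ on a finite projective line, split the sum into narrow sectors, and apply H\"older's inequality. Completing a high moment and applying Weil's bound goes back to Davenport and Erd\H os~\cite{DE} and Burgess~\cite{Bu}, and for Kloosterman fractions to Friedlander and Iwaniec~\cite{FI}. The action on the projective line has been used for bilinear forms in Kloosterman sums by Shkredov~\cite{Sh} and Pascadi~\cite{Pa}. Overlaps between sectors are controlled by a lattice point count of the kind used by Sarnak and Xue~\cite{SX} and in~\cite{GM2}.

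In Section~\ref{primes} we reduce bilinear sums to linear sums, as in~\cite{DFI}, and detect primes with Heath-Brown's identity.

\section{Arithmetic of the $S$-integers}\label{prelim}
\subsection{Notation}
Fix a finite set $S$ of places of $F$. It contains the archimedean places, the primes below the conductor of $\chi$, and the primes dividing $2\fc\mathfrak D$, the leading coefficient of $f$ or its discriminant. We take $S$ so large that the rings of $S$-integers $R\subset F$ and $R_E\subset E$ are principal. Then $R_E=R[\theta]$, and $R_E$ is unramified over $R$.

Put $F_S=\prod_{v\in S}F_v$ and $E_S=F_S\otimes_FE$. For $y\in F_S$ let $|y|=\prod_{v\in S}|y|_v$, where $|\cdot|_v$ is the module of $F_v$. Writing $\Nm$ for the absolute norm of an ideal, we have $\Nm(qR)=|q|$ and $\Nm(\xi R_E)=|N\xi|$. \emph{A real number $t>0$ is regarded as the element of $F_S$ equal to $t$ at the archimedean places and to $1$ at the others.} Thus $|t|=t^n$.

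Let $G=SL_2(F_S)$ and $\Gamma=SL_2(R)$. The group $G$ is unimodular, and $\Gamma$ is a discrete subgroup of finite covolume. Put $\Gamma_\infty=\un(R)$, and let $\Gamma_0(q)\subseteq\Gamma$ be defined by $q\mid c$.

Let $\psi$ be the restriction to $F_S$ of the character of $\mathbb A_F/F$ that equals $e(\Tr_{F/\Q}(\cdot))$ on $F_\infty$. It is trivial on $R$, and on no larger fractional ideal of $R$.

A \emph{fixed} object may depend on $F,f,\fc,\chi,S$ and the compact set supporting $w$, and so may all implied constants. We write $\cC$ for a fixed compact subset of $F_S$ or $E_S$, and $\cC^\times$ for a fixed compact subset of $F_S^\times$ or $E_S^\times$. These sets may change from line to line.

By the $S$-unit theorem, $R^\times$ is discrete and cocompact in $F_S^\times/\R_{>0}$, and likewise for $E$. Hence every nonzero ideal of $R_E$ has a generator $\xi\in r\cC^\times$ with $r=|N\xi|^{1/2n}$. We call such elements \emph{balanced}, and we choose one balanced generator for each ideal.

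\begin{definition}
A smooth function on $E_S$ or $M_2(F_S)$ is \emph{admissible} if it is supported in a fixed compact set, is invariant under translation by a fixed open subgroup of the non-archimedean factor, and has archimedean derivatives of order $j\ge0$ bounded by $O_j(H^j)$. A \emph{weight} is an admissible function on $E_S$ supported in $\cC^\times$.
\end{definition}

\subsection{Standard estimates}
We use freely the divisor bound, and the fact that there are $O(Y)$ ideals of norm at most $Y$.

\begin{lemma}\label{count}
Let $y\in F_S^\times$ and $0\ne q\in R$.
\begin{enumerate}
\item[(a)] The set $y\cC$ contains $O(|y|/|q|)$ nonzero multiples of $q$. Every translate of $\cC$ contains $O(1)$ elements of $R$.
\item[(b)] The ideal $qR$ has $O_\varepsilon((1+|y|)^\varepsilon)$ generators in $y\cC$, and $O(1)$ generators in $y\cC^\times$.
\end{enumerate}
The same holds for $R_E$, with $|N\cdot|$ in place of $|\cdot|$.
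\end{lemma}
\begin{proof}
For (a), divide by $q$ and multiply by a unit to reduce to $q=1$ and $y\in\R_{>0}$. Nonzero elements of $R$ have module at least $1$, so we may assume $y\gg1$. The points counted lie in a fixed fractional ideal of $\cO$ and have archimedean size $O(y)$, so there are $O(y^n)$ of them.

For (b), a generator $q'\in y\cC$ has $|q'|\ge1$. Hence $-\log|y|-O(1)\le\log|q'/y|_v\le O(1)$ for every $v\in S$, and we count points of the logarithmic unit lattice. The two $O(1)$ bounds follow from discreteness.
\end{proof}

\begin{lemma}[Weil's bounds]\label{weil}
\begin{enumerate}
\item[(a)] For $h,c\in R$ with $c\ne0$,
\[
\mathrm{Kl}(h;c):=\sum_{\substack{a,d\bmod c\\ ad\equiv1}}\psi\Bigl(\frac{h(a+d)}c\Bigr)\ll_\varepsilon|c|^{1/2+\varepsilon}|(h,c)|^{1/2}.
\]
\item[(b)] Let $\psi'$ be a nontrivial additive character of a finite field $\mathbb F$. Let $\rho\in\mathbb F(z)$ have $j\ge1$ poles on $\PP^1(\overline{\mathbb F})$, all simple. Then the sum of $\psi'(\rho(z))$ over the points of $\PP^1(\mathbb F)$ that are not poles has absolute value at most $(2j-2)(\#\mathbb F)^{1/2}$.
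\end{enumerate}
\end{lemma}
See~\cite{BM} for (a) and~\cite{MM} for (b).

\subsection{Primitive elements}
Call $\xi=c\theta+d\in R_E$ \emph{primitive} if $cR+dR=R$. As there is no ramification, this means that $\xi$ and $\bar\xi$ are coprime. A primitive element is therefore a product of split primes, no two of which are conjugate. If $\xi_1$ and $\xi_2$ are primitive, then $\xi_1\xi_2$ is primitive exactly when $\xi_1$ and $\bar\xi_2$ are coprime.

The map $\gamma\mapsto\xi(\gamma)$ is a bijection from $\Gamma_\infty\backslash\Gamma$ to the primitive elements. By~\eqref{ident}, $\nu(\gamma)\equiv\theta\pmod{\xi(\gamma)}$. So for primitive $\xi$ the map $R/(N\xi)\to R_E/(\xi)$ is onto, and it is an isomorphism because both sides have the same size.

\begin{definition}
For $h\in R$ and primitive $\xi$, let $\Psi_h(\xi)=\psi(h\nu/N\xi)$, where $\nu\in R$ is any element with $\nu\equiv\theta\pmod\xi$. If $\xi$ is not primitive, let $\Psi_h(\xi)=0$.
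\end{definition}
In particular, $\Psi_h(\xi(\gamma))=\psi(hx(\gamma))$ for $\gamma\in\Gamma$.

\section{The bound for linear sums: an overview}\label{overview}
Throughout Sections~\ref{overview}--\ref{fourth}, $W$ is a weight, $t\ge1$ is real, $\delta\in R_E$ is primitive and balanced, and $q=N\delta$. The frequency $h\in R$ is nonzero and satisfies $h/q\in H\cC$. Put
\[
\cL=\sum_{\eta\in R_E}W(\eta/t)\Psi_h(\delta\eta),\qquad M=|t|^2,\qquad Q=|q|,\qquad Q_0=Q\prod_{\fp\,\|\,q,\ \fp\,\nmid\,h}(\Nm\fp)^{-1}.
\]
Note that $|(h,q)|\le Q_0$, and that trivially $\cL\ll M$. We write $A\lll B$ for $A\ll_\varepsilon H^C(MQ)^\varepsilon B$, where $C$ depends only on $n$.

\begin{theorem}\label{linear}
We have $\cL\lll Q_0^{1/4}\bigl(M^{11/12}+M^{3/4}Q^{3/16}\bigr)$.
\end{theorem}

This follows from the next two theorems, using the first if $Q\le M^{2/3}$ and the second otherwise.

\begin{theorem}\label{thmA}
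We have $\cL\lll M^{1/2}Q^{1/2}+Q_0^{1/4}M^{3/4}Q^{1/4}$.
\end{theorem}

\begin{theorem}\label{thmB}
We have $\cL\lll Q_0^{1/8}\bigl(M^{3/4}Q^{3/16}+MQ^{-1/8}\bigr)$.
\end{theorem}

\section{Bounding $\cL$ by a second moment}\label{second}
In this section we prove Theorem~\ref{thmA}. Put $t_1=Q^{1/2n}t$, so that $|t_1|^2=MQ$. Since $\delta$ is balanced, $W(\eta/t)=W_1(\delta\eta/t_1)$ for a weight $W_1$, and $ht_1^{-2}\in H\cC$.

Choose $\tau\in\Gamma$ with $\xi(\tau)=\delta$. The rows of $\tau$ give an $R$-basis $\delta',\delta$ of $R_E$, and comparing indices shows that $\delta R_E=Rq\delta'+R\delta$. Since $\xi(\gamma\tau)=c\delta'+d\delta$, we have $\delta\mid\xi(\gamma\tau)$ exactly when $\gamma\in\Gamma_0(q)$. Therefore $\cL=P_\phi(\tau)$, where
\[
P_\phi(g)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(q)}\phi(\gamma g),\qquad \phi(g)=W_1(\xi(g)/t_1)\,\psi(hx(g)).
\]

\subsection{From a value to a norm}
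Let $\mathbf r(g)$ be the bottom row of $g$. The function $\phi$ satisfies
\begin{equation}\label{seed}
\phi(\un(y)g)=\psi(hy)\phi(g),\qquad \phi(g)=0\ \text{ unless }\ \mathbf r(g)\in t_1\mathcal K,
\end{equation}
where $\mathcal K$ is a fixed compact subset of $\prod_v(F_v^2\setminus\{0\})$. Each $g$ in its support has the form $\un(y)\diag(t_1^{-1},t_1)g_0$ with $g_0$ in a fixed compact set. For $u$ near the identity,~\eqref{ident} gives
\[
\phi(gu)=\psi(hy)\,W_1(\xi(g_0u))\,\psi\bigl(ht_1^{-2}x(g_0u)\bigr).
\]
So $\phi$ is right invariant under a fixed compact open subgroup at the finite places. Moreover, if $\mathcal D$ is a fixed left invariant differential operator of order $j$ at the archimedean places, then $\mathcal D\phi\ll H^j$, and $\mathcal D\phi$ again satisfies~\eqref{seed}.

Fix a small neighbourhood $U$ of the identity with $UU^{-1}\cap\Gamma=\{1\}$. Since $\tau^{-1}\Gamma_0(q)\tau\subseteq\Gamma$, the set $\tau U$ injects into $\Gamma_0(q)\backslash G$. The Sobolev inequality on $U$ now gives
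\[
|P_\phi(\tau)|^2\ll\sum_{\mathcal D}\int_U|P_{\mathcal D\phi}(\tau u)|^2du\le\sum_{\mathcal D}\int_{\Gamma_0(q)\backslash G}|P_{\mathcal D\phi}(g)|^2dg,
\]
where $\mathcal D$ runs over a fixed finite set of operators of order at most $2n$. The implied constant does not depend on $q$ or $\tau$. Theorem~\ref{thmA} is thus a consequence of the following claim.

\subsection{Bounding the norm}
\begin{claim}
If $\phi$ is continuous, $|\phi|\le1$, and~\eqref{seed} holds, then
\[
\int_{\Gamma_0(q)\backslash G}|P_\phi|^2\lll MQ+Q_0^{1/2}M^{3/2}Q^{1/2}.
\]
\end{claim}
\begin{proof}
Unfolding, the integral equals
\[
\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(q)}\int_{\Gamma_\infty\backslash G}\overline{\phi(g)}\,\phi(\gamma g)\,dg .
\]
Write $g=\un(y)g_{\mathbf r}$, where $g_{\mathbf r}$ has bottom row $\mathbf r$. In these coordinates Haar measure is $dy\,d\mathbf r$, and $t_1\mathcal K$ has measure $O(MQ)$.

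The terms with $c=0$ have $\gamma=\diag(\upsilon^{-1},\upsilon)$ with $\upsilon\in R^\times$. The support condition forces $\upsilon\in\cC^\times$. So there are $O(1)$ such terms, and they contribute $O(MQ)$.

If $c\neq0$, then $\gamma=\un(a/c)\,\mathsf w_c\,\un(d/c)$ with $\mathsf w_c=\smat0{-1/c}c0$. Summing over $d$ in a class modulo $c$ unfolds the integral to $G$. By~\eqref{seed}, these terms contribute
\[
\sum_{0\ne c\in qR}\mathrm{Kl}(h;c)\,I(c),\qquad I(c)=\int_G\overline{\phi(g)}\,\phi(\mathsf w_cg)\,dg .
\]
The row $\mathbf r(\mathsf w_cg)$ is $c$ times the top row of $g$. Suppose that this row and $\mathbf r(g)$ both lie in $t_1\mathcal K$. Taking their determinant gives $c\in t_1^2\cC$. Also, for fixed $\mathbf r$, the coordinate $y$ lies in a translate of $c^{-1}\cC$. Hence $I(c)\ll MQ/|c|$.

By Lemmas~\ref{count}(b) and~\ref{weil}(a), the contribution is
\[
\lll MQ\cdot\frac{|(h,q)|^{1/2}}{Q^{1/2}}\sum_{\Nm\mathfrak a\ll M}\Bigl(\frac{\Nm(h,\mathfrak a)}{\Nm\mathfrak a}\Bigr)^{1/2},
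\]
where $\mathfrak a=(c/q)$. Each divisor of $h$ contributes $O(M^{1/2})$ to the last sum, and $1\le|h|\ll H^nQ$. The claim follows.
\end{proof}

\section{Bounding $\cL$ by a fourth moment}\label{fourth}
In this section we prove Theorem~\ref{thmB}. We may assume $Q\le M^4$, since otherwise the trivial bound is stronger. Define
\[
K=Q^{1/4},\qquad J=M/K,\qquad s=K^{1/2n},\qquad \ell=J^{1/2n}.
\]
Then $s,\ell\ge1$ and $t=s\ell$.

\subsection{Passing to the projective line}
Let $z_0\in R/(q)\cong R_E/(\delta)$ be the class of $\bar\theta$. The group $\Gamma$ acts on $\PP^1(R/(q))$ by fractional linear maps. Define $\sigma(z)=\psi(-hz/q)$ at the points $z=(z:1)$, and $\sigma=0$ at all other points.

\begin{lemma}\label{moebius}
For $\gamma\in\Gamma$ we have $\Psi_h(\delta\xi(\gamma))=\psi(hx(\gamma)/q)\,\sigma(\gamma z_0)$.
\end{lemma}
\begin{proof}
Let $\eta=\xi(\gamma)$. Then $cz_0+d\equiv\bar\eta\pmod\delta$, so both sides vanish unless $\bar\eta$ is coprime to $\delta$. In that case let $z\in R$ represent $\gamma z_0$, so that $\delta\mid a\bar\theta+b-z\bar\eta$. By~\eqref{ident},
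\[
\nu(\gamma)-zN\eta-\theta=\eta\,(a\bar\theta+b-z\bar\eta)\equiv0\pmod{\delta\eta}.
\]
So $\nu(\gamma)-zN\eta$ is the root attached to $\delta\eta$. Dividing it by $qN\eta$ gives $(x(\gamma)-z)/q$.
\end{proof}

Fix $\omega,\omega_1\in C_c^\infty(F_S)$ with $\sum_{k\in R}\omega(y+k)=1$ for all $y$, and $\omega_1(r^{-2})=1$ for all real $r\ge1$. Normalize the measure on $F_S$ so that $\int\omega=1$. For $A\in M_2(F_S)$ put
\[
\Phi_0(A)=W(\xi(A))\,\omega(x(A))\,\psi(hx(A)/q)\,\omega_1(\det A).
\]
On its support $\xi(A)\in\cC^\times$, while $\nu(A)$ and $\det A$ are bounded. By~\eqref{ident} the top row of $A$ is then bounded too. So $\Phi_0$ is admissible. Since $x(\gamma/t)=x(\gamma)$, Lemma~\ref{moebius} gives
\begin{equation}\label{unfolded}
\cL=\sum_{\gamma\in\Gamma}\Phi_0(\gamma/t)\,\sigma(\gamma z_0).
\end{equation}

On the support of $\Phi_0$ the bottom row is nonzero at every place. We use a fixed partition of unity to split $\Phi_0$ into $O(1)$ pieces, and treat each piece separately. We may then assume that $\Phi_0(A)=\Phi_1(Ak)$, where $k\in G$ is fixed and $\Phi_1$ is admissible and supported where $A_{21}\in\cC^\times$.

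\subsection{Splitting into sectors}
For $y\in F_S$ put
\[
g_y=k\,\un(y)\diag(\ell^{-1},\ell),\qquad
\Phi_y(A)=\Phi_1\bigl(A\diag(1,\ell^{-2})\un(-y)\bigr)\,\omega(A_{22}/A_{21})\,\omega_1(\det A).
\]
If $\gamma k$ has bottom row $(c,d)$, then
\[
\Phi_y(\gamma g_y/s)=\Phi_0(\gamma/t)\,\omega\bigl(\ell^2(y+d/c)\bigr).
\]
This vanishes unless $y$ lies in a fixed compact set $\mathcal Y$, and its integral over $y$ is $J^{-1}\Phi_0(\gamma/t)$. Hence~\eqref{unfolded} becomes
\begin{equation}\label{sectors}
\cL=J\int_{\mathcal Y}V_{\Phi_y}(g_y)\,dy,\qquad\text{where }\ V_\Phi(g)=\sum_{\gamma\in\Gamma}\Phi(\gamma g/s)\,\sigma(\gamma z_0).
\end{equation}
Each $V_\Phi$ is left invariant under the stabilizer $\Gamma'$ of $z_0$ in $\Gamma$. All $L^p$ norms below are taken on $\Gamma'\backslash G$, with the measure induced by the fixed Haar measure on $G$.

We next remove the dependence of $\Phi_y$ on $y$. The three factors defining $\Phi_y$ bound, in turn, the first column of $A$, the entry $A_{22}$ and the entry $A_{12}$. So the $\Phi_y$ with $y\in\mathcal Y$ are admissible. Let $U$ be a small fixed compact neighbourhood of the identity in $G$, and put $\Phi_{y,u}(A)=\Phi_y(Au^{-1})$ for $u\in U$. These functions are also admissible. They are supported in one fixed compact set $\mathcal A$ on which $A_{21}\in\cC^\times$, and
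\[
V_{\Phi_y}(g_y)=V_{\Phi_{y,u}}(g_yu).
\]
By Fourier inversion on $M_2(F_S)$,
\[
\Phi_{y,u}=\int\widehat\Phi_{y,u}(Z)\,\Phi^Z\,dZ,\qquad \Phi^Z(A)=\mathbf 1_{\mathcal A}(A)\,\psi(\operatorname{tr}AZ).
\]
Admissibility gives a majorant $|\widehat\Phi_{y,u}(Z)|\le\Xi(Z)$, independent of $y$ and $u$, with $\int\Xi\ll H^{4n}$. Put $V^*=\int\Xi(Z)|V_{\Phi^Z}|\,dZ$. Averaging~\eqref{sectors} over $u$ and folding, we get
\[
\cL\ll J\int_{\mathcal Y}\int_UV^*(g_yu)\,du\,dy=\int_{\Gamma'\backslash G}V^*m,\qquad
m(g)=J\sum_{\gamma\in\Gamma'}\vol\{y\in\mathcal Y:\gamma g\in g_yU\}.
\]
Clearly $\|m\|_1\ll J$. By the inequalities of H\"older and Minkowski,
\begin{equation}\label{holder}
\cL\ll\|V^*\|_4\,\|m\|_1^{1/2}\|m\|_2^{1/2}\ll H^{4n}J^{1/2}\|m\|_2^{1/2}\sup_Z\|V_{\Phi^Z}\|_4 .
\end{equation}
We shall prove the following two bounds.

\begin{claim}\label{claimV}
If $\Phi$ is measurable and $|\Phi|\le\mathbf 1_{\mathcal A}$, then $\|V_\Phi\|_4^4\lll QK^2+(QQ_0)^{1/2}K^4$.
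\end{claim}

\begin{claim}\label{claimm}
We have $\|m\|_2^2\lll J(1+J/Q)$.
\end{claim}

Since $K=Q^{1/4}$, inserting these into~\eqref{holder} gives
\[
\cL\lll Q_0^{1/8}Q^{3/8}J^{3/4}(1+J/Q)^{1/4}.
\]
As $J=MQ^{-1/4}$, this is Theorem~\ref{thmB}.

\subsection{Bounding the fourth moment}
\begin{proof}[Proof of Claim~\ref{claimV}]
The points $\tau^{-1}z_0$, for $\tau\in\Gamma'\backslash\Gamma$, are distinct. Therefore
\[
\|V_\Phi\|_4^4\le\int_{\Gamma\backslash G}\ \sum_{z\in\PP^1(R/(q))}\Bigl|\sum_{\gamma\in\Gamma}\Phi(\gamma g/s)\sigma(\gamma z)\Bigr|^4dg .
\]
As $\Gamma\backslash G$ has finite volume, it is enough to bound the integrand uniformly in $g$. Put $\Sigma=\{\gamma\in\Gamma:\gamma g/s\in\mathcal A\}$. The integrand is at most
\[
\sum_{\gamma_1,\dots,\gamma_4\in\Sigma}|\mathcal S|,\qquad
\mathcal S=\sum_{z\in\PP^1(R/(q))}\sigma(\gamma_1z)\sigma(\gamma_2z)\overline{\sigma(\gamma_3z)\sigma(\gamma_4z)} .
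\]

\textbf{The set $\Sigma$.} Let $j(\gamma_1,\gamma_2)$ be the lower left entry of $\gamma_2\gamma_1^{-1}=(\gamma_2g)(\gamma_1g)^{-1}$. For $\gamma_1,\gamma_2\in\Sigma$ it lies in $R\cap s^2\cC$. We claim that $\gamma_1$ and $j=j(\gamma_1,\gamma_2)$ determine $\gamma_2\in\Sigma$ up to $O(1)$ choices.

Let $(j,j')$ be the bottom row of $\gamma_2\gamma_1^{-1}$, and let $a_i\in s\cC$ and $c_i\in s\cC^\times$ be the entries of the first column of $\gamma_ig$. Then $c_2=ja_1+j'c_1$. So $j'\in-ja_1/c_1+\cC$, which leaves $O(1)$ choices for $j'$. Now $\gamma_2$ is known up to left multiplication by $\un(b)$ with $b\in R$. This operation adds $b$ to $a_2/c_2$, which must stay in $\cC$, so there are $O(1)$ choices for $b$.

By Lemma~\ref{count}(a) we conclude that $\#\Sigma\ll K$, and that for each $\gamma_1\in\Sigma$,
\begin{equation}\label{gcd}
\sum_{\substack{\gamma_2\in\Sigma\\ j(\gamma_1,\gamma_2)\ne0}}|(j(\gamma_1,\gamma_2),q)|\ll\sum_{\mathfrak a\mid q}\Nm\mathfrak a\cdot\frac K{\Nm\mathfrak a}\lll K .
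\end{equation}
The condition $j(\gamma_1,\gamma_2)=0$ is an equivalence relation on $\Sigma$, with classes of size $O(1)$.

\textbf{Degenerate quadruples.} There are $O(K^2)$ quadruples in which every member is equivalent to another member. For these we use $|\mathcal S|\le\#\PP^1(R/(q))\lll Q$.

\textbf{The other quadruples.} For some $i$ the product $\Pi=\prod_{l\ne i}j(\gamma_i,\gamma_l)$ is nonzero. By the Chinese remainder theorem, $\mathcal S$ factors over the prime powers dividing $q$.

Suppose that $\fp\,\|\,q$ and $\fp\nmid h\Pi$. Up to at most four omitted terms, the factor at $\fp$ is the sum of a nontrivial additive character over the values of
\[
\gamma_1z+\gamma_2z-\gamma_3z-\gamma_4z .
\]
This rational function has at most four poles, all simple. The pole $\gamma_i^{-1}\infty$ is not cancelled, because $\gamma_i^{-1}\infty\equiv\gamma_l^{-1}\infty\pmod\fp$ would mean that $\fp\mid j(\gamma_i,\gamma_l)$. By Lemma~\ref{weil}(b), the factor is at most $10(\Nm\fp)^{1/2}$ in absolute value.

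Bounding the remaining factors trivially gives $\mathcal S\lll(QQ_0)^{1/2}|(\Pi,q)|^{1/2}$. By three applications of~\eqref{gcd}, these quadruples contribute $\lll(QQ_0)^{1/2}K^4$.
\end{proof}

\subsection{Bounding the overlap of the sectors}
\begin{proof}[Proof of Claim~\ref{claimm}]
Unfolding gives
\begin{equation}\label{overlap}
\|m\|_2^2\ll J^2\sum_{\gamma\in\Gamma'}\vol\{(y,y')\in\mathcal Y^2:g_y^{-1}\gamma g_{y'}\in UU^{-1}\}.
\end{equation}
Write $k^{-1}\gamma k=\smat abcd$. Then
\[
g_y^{-1}\gamma g_{y'}=\mat{a'}{\ell^2b'}{\ell^{-2}c}{d'},\qquad a'=a-cy,\quad d'=d+cy',\quad b'=a'y'+b-dy .
\]
Let $\|\gamma\|_v$ be the largest $v$-adic module of an entry of $\gamma$, and put $J_v=|\ell|_v^2$. If the displayed matrix is bounded, then at each $v\in S$,
\[
|a'|_v,\ |d'|_v\ll1,\qquad |b'|_v\ll J_v^{-1},\qquad |a'd'-1|_v\ll|c|_vJ_v^{-1},\qquad\|\gamma\|_v\asymp\max(1,|c|_v)\ll J_v .
\]

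We bound the measure of the pairs $(y_v,y'_v)$. If $|c|_v\ge1$, then $(a',d')$ lies in a set of measure $O(|c|_v/J_v)$, so $(y_v,y_v')$ lies in a set of measure $O(1/(|c|_vJ_v))$. If $|c|_v<1$, then either $J_v\ll1$ or $|a'|_v\gg1$. In both cases, for each $y_v$, the variable $y_v'$ lies in a set of measure $O(1/J_v)$. Thus the local measure is always $O(1/(\|\gamma\|_vJ_v))$, and~\eqref{overlap} yields
\begin{equation}\label{latticesum}
\|m\|_2^2\ll J\sum_{\substack{\gamma\in\Gamma'\\ \|\gamma\|_v\ll J_v\ (v\in S)}}\ \prod_{v\in S}\|\gamma\|_v^{-1}.
\end{equation}

Now let $\smat abcd$ denote $\gamma$ itself, and put
\[
\alpha=a\bar\theta+b-\theta(c\bar\theta+d),\qquad \beta=a\bar\theta+b-\bar\theta(c\bar\theta+d).
\]
The pair $(\alpha,\beta)\in R_E^2$ determines $\gamma$, and~\eqref{ident} gives $N\beta-N\alpha=(\theta-\bar\theta)^2$. The condition $\gamma z_0=z_0$ says that $\delta\mid\beta$.

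Split~\eqref{latticesum} into $O((\log2M)^n)$ ranges $\|\gamma\|_v\asymp|\rho|_v$, where $\rho\in F_S^\times$ and $1\ll|\rho|\ll J$. In such a range $\alpha,\beta\in\rho\cC$. By Lemma~\ref{count}(a) there are $O(1+|\rho|^2/Q)$ choices for $\beta$. Each determines $N\alpha$, and so leaves $O(M^\varepsilon)$ choices for $\alpha$, by the divisor bound and Lemma~\ref{count}(b). The range therefore contributes $\lll|\rho|^{-1}+|\rho|/Q\ll1+J/Q$ to the sum in~\eqref{latticesum}.
\end{proof}

This completes the proof of Theorem~\ref{thmB}, and hence of Theorem~\ref{linear}.

\section{Equidistribution to prime moduli}\label{primes}
From now on $t$ is large, $X=|t|^2$, and $A\lll B$ means $A\ll_\varepsilon H^CX^\varepsilon B$. Let $\Lambda$ be the von Mangoldt function on the ideals of $R_E$.

\begin{theorem}\label{primesum}
If $W$ is a weight and $0\neq h\in R\cap H\cC$, then
\[
\sum_{\xi\in R_E}\Lambda(\xi R_E)\,W(\xi/t)\,\Psi_h(\xi)\lll X^{47/48}.
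\]
\end{theorem}

Below, $\lambda$ runs over the chosen balanced generators that are primitive and satisfy $|N\lambda|\asymp L$, and $\eta$ runs over all of $R_E$. We assume $1\le L\le X$ and put $M=X/L$. The coefficients $a(\eta)$ and $b(\lambda)$ are arbitrary complex numbers of size $O_\varepsilon(X^\varepsilon)$.

Let $P(\lambda)$ be the absolute norm of the powerful part of the ideal $\lambda R_E$. Since $\sum(\Nm\mathfrak a)^{-3/4}$ converges over powerful ideals $\mathfrak a$, we have
\begin{equation}\label{powerful}
\sum_{(\lambda):\ |N\lambda|\le Y}P(\lambda)^{1/4}\ll Y .
\end{equation}

\subsection{Linear sums}
\begin{claim}\label{typeI}
For every weight $W'$,
\[
\sum_\lambda b(\lambda)\sum_\eta W'(\eta/M^{1/2n})\,W(\lambda\eta/t)\,\Psi_h(\lambda\eta)\lll X^{11/12}L^{1/12}+X^{3/4}L^{7/16}.
\]
\end{claim}
\begin{proof}
As $\lambda$ is balanced, the product of the two smooth factors is a weight evaluated at $\eta/M^{1/2n}$, and $h/N\lambda\in H\cC$. Apply Theorem~\ref{linear} with $\delta=\lambda$, noting that $Q_0\le|h|P(\lambda)\ll H^nP(\lambda)$. Then sum over $\lambda$ using~\eqref{powerful}.
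\end{proof}

\subsection{Bilinear sums}
\begin{claim}\label{typeII}
If $X^{1/24}\le L\ll X^{1/3}$, then
\[
\mathcal B:=\sum_\lambda\sum_\eta a(\eta)b(\lambda)\,W(\lambda\eta/t)\,\Psi_h(\lambda\eta)\lll X^{47/48}.
\]
\end{claim}
\begin{proof}
We first arrange that $\lambda_1\lambda_2$ is primitive for all $\lambda_1,\lambda_2$ in the support of $b$. From each pair of conjugate split primes select one, uniformly and independently at random. If $\lambda$ has $j$ distinct prime factors, then all of them are selected with probability $2^{-j}$. So $b(\lambda)$ is the expectation of $2^jb(\lambda)$ times the indicator of this event. Since $2^j\ll X^\varepsilon$, it is enough to treat a single selection.

Only $O(M)$ elements $\eta$ occur, all in $M^{1/2n}\cC^\times$. By Cauchy--Schwarz,
\[
|\mathcal B|^2\lll M\sum_{\lambda_1,\lambda_2}\Bigl|\sum_\eta W(\lambda_1\eta/t)\overline{W(\lambda_2\eta/t)}\,\Psi_h(\lambda_1\eta)\overline{\Psi_h(\lambda_2\eta)}\Bigr|.
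\]
The terms with $\lambda_1=\lambda_2$ contribute $O(LM)$ to the double sum.

Suppose that $\lambda_1\ne\lambda_2$. Then $N\lambda_1\ne N\lambda_2$, as only selected primes occur. The elements $\lambda_1\eta$ and $\lambda_2\eta$ are both primitive exactly when $\lambda_1\lambda_2\eta$ is, and a root modulo the last element is also a root modulo the first two. Hence
\[
\Psi_h(\lambda_1\eta)\overline{\Psi_h(\lambda_2\eta)}=\Psi_{h'}(\lambda_1\lambda_2\eta),\qquad h'=h(N\lambda_2-N\lambda_1)\ne0 .
\]
Put $\delta=\lambda_1\lambda_2$ and $q=N\delta$. Then $\delta$ is balanced, and $h'/q=h/N\lambda_1-h/N\lambda_2\in H\cC$. A prime $\fp\,\|\,q$ divides just one of $N\lambda_1$ and $N\lambda_2$, so it divides $h'$ only if it divides $h$. Thus Theorem~\ref{linear} applies with $Q\asymp L^2$ and $Q_0\le|h|P(\delta)$. Summing by~\eqref{powerful} and the divisor bound, we obtain
\[
|\mathcal B|^2\lll M\Bigl(LM+L^2\bigl(M^{11/12}+M^{3/4}L^{3/8}\bigr)\Bigr)=X^2\bigl(L^{-1}+M^{-1/12}+M^{-1/4}L^{3/8}\bigr).
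\]
In the stated range of $L$, the last bracket is $O(X^{-1/24})$.
\end{proof}

\subsection{Detecting the primes}
\begin{proof}[Proof of Theorem~\ref{primesum}]
Choose $z\asymp X^{1/3}$ so that all ideals in the sum have norm at most $z^3$. Let $\mu_z$ be the M\"obius function restricted to ideals of norm at most $z$. On the ideals in the sum, Heath-Brown's identity~\cite{HB} reads
\[
\Lambda=\sum_{j=1}^3(-1)^{j-1}\binom3j\,\mu_z^{*j}*1^{*(j-1)}*\log\Nm .
\]
Apply a smooth dyadic partition of unity to the norm of each variable. This gives $O((\log X)^6)$ sums, whose variables have sizes $X_i\ge1$ with $\prod X_i\asymp X$. Let $C_1$ be a large constant.

If some subproduct of the $X_i$ lies in $[X^{1/24},C_1X^{1/3}]$, then Claim~\ref{typeII} applies.

Otherwise each $X_i$ is below $X^{1/24}$ or above $C_1X^{1/3}$. The small ones have product below $X^{1/24}$, for if not, some subproduct would lie in $[X^{1/24},X^{1/12}]$. There are at most two large ones, and they do not carry $\mu_z$. So some variable with coefficient $1$ or $\log$ has size $\gg X^{23/48}$. Claim~\ref{typeI} then applies with $L\ll X^{25/48}$. It gives the bound $X^{553/576}+X^{751/768}\ll X^{47/48}$.
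\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem~\ref{weyl}]
Put $t=T^{1/2}$. Proper prime powers contribute $O(X^{1/2+\varepsilon})$ to Theorem~\ref{primesum}. Also, $W(y)\log X/\log(X|Ny|)$ is a weight whenever $W$ is. So under the hypotheses of that theorem,
\begin{equation}\label{unweighted}
\sum_{\xi\text{ prime}}W(\xi/t)\Psi_h(\xi)\lll X^{47/48}.
\end{equation}

We express the sum of Theorem~\ref{weyl} in this form. Fix a smooth compactly supported function $\varrho$ on $E_S^\times/\R_{>0}$ with $\sum_{\upsilon\in R_E^\times}\varrho(\upsilon\xi)=1$. For $y\in F_S^\times$, put $w_S(y)=w(y_\infty)$ if $\operatorname{ord}_vy=\operatorname{ord}_v\fc$ at every finite $v\in S$, and $w_S(y)=0$ otherwise.

For large $T$, the primes $\fp$ in the sum lie outside $S$, and the roots modulo $\fp$ correspond bijectively to the split primes $\fP$ above $\fp$. Sum over all generators $\xi$ of $\fP R_E$, with weight $\varrho(\xi)$. For each of them, $\varpi=\upsilon N\xi$ for a unique $\upsilon\in R^\times$. Conversely, a primitive prime $\xi$ and a unit $\upsilon$ with $w_S(\upsilon N\xi/T)\ne0$ come from a unique pair in $\cR$.

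We have $\chi(\fP)=\chi_S(\xi)^{-1}$, where $\chi_S$ is the restriction of $\chi$ to $E_S^\times$. Since $h\nu/\varpi\in\mathfrak D^{-1}\fp^{-1}$, the finite components of $\psi$ are trivial at this element. Hence
\[
e\bigl(\Tr_{F/\Q}(h\nu/\varpi)\bigr)=\psi(h\nu/\varpi)=\Psi_{h/\upsilon}(\xi).
\]
The sum of Theorem~\ref{weyl} is therefore
\[
\chi_S(t)^{-1}\sum_{\upsilon\in R^\times}\ \sum_{\xi\text{ prime}}W_\upsilon(\xi/t)\,\Psi_{h/\upsilon}(\xi),\qquad W_\upsilon(y)=\varrho(y)\,\chi_S(y)^{-1}w_S(\upsilon Ny).
\]
If $W_\upsilon(y)\ne0$, then $|Ny|\asymp1$. The support of $\varrho$ then gives $y\in\cC^\times$, and so $\upsilon\in\cC^\times$. Thus only a fixed finite set of units occurs. For each of them $W_\upsilon$ is a weight and $h/\upsilon\in R\cap H\cC$, so~\eqref{unweighted} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $H\le T$ be large. Smoothing at scale $1/H$ gives functions $0\le w^-\le\mathbf 1_\Omega\le w^+\le1$ as in Theorem~\ref{weyl}. They differ only within $O(1/H)$ of the boundary of $\Omega$. Counting points of $\fc$ near the boundary of $T\Omega$ gives
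\[
\sum_\cR w^\pm(\varpi/T)=\#\cR(T)+O(X/H).
\]
In the same way we obtain $0\le\beta^-\le\mathbf 1_B\le\beta^+$ on $\T$, with integrals $\vol(B)+O(1/H)$. Their Fourier coefficients at $h\in\mathfrak D^{-1}$ are $O_j((1+\|h\|/H)^{-j})$.

Expand $\beta^\pm$ in a Fourier series. To each $h\ne0$ apply Theorem~\ref{weyl}, with $\chi=1$ and with $H+\|h\|$ in place of $H$. This gives
\[
\sum_\cR w^\pm(\varpi/T)\,\beta^\pm(\nu/\varpi)=\vol(B)\,\#\cR(T)+O\bigl(X/H+H^{C+n}X^{47/48+\varepsilon}\bigr).
\]
The number we want lies between these two sums. Take $H=X^\kappa$ with $\kappa=1/(50(C+n+1))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (a), note that $\#\cR(T)\ll X/\log X$. By the Stone--Weierstrass theorem, we may take $\Theta$ to be a polynomial on $\Omega$ times a character of $(S^1)^k\times\T$. If the character is trivial on $\T$, there is nothing to prove. Otherwise smooth $\mathbf 1_\Omega$ as above and apply Theorem~\ref{weyl}.

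For (b), take $\fc=\cO$, let $\Omega$ be a small ball about $1$, and let $B$ be a box at the origin with sides $T^{-\kappa/2}$. By Theorem~\ref{main} and the remark after it, for every large $T$ some pair in $\cR(T)$ has $\nu/\varpi\in B$. Its root has a representative $\nu\in\cO$ with $\|\nu\|\ll T^{1-\kappa/2}$. The nonzero value $f(\nu)$ is divisible by the prime $\varpi$, whose norm is $\asymp T^n$. Letting $T\to\infty$ proves (b).
\end{proof}

\end{document}
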